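# Secret correlation and multi-user capacity are uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm approximates the long-run max-min value of a finite repeated game in which two teammates with private i.i.d. signals face one opponent. We prove the same for the capacity regions of three discrete memoryless channels: the three-receiver broadcast channel, the three-user interference channel, and the two-user interference channel with feedback. None of these problems therefore has a computable single-letter solution. The proofs reduce from MIP\* = RE. The main analytic tool is a dimension-free estimation bound for arbitrary couplings of two Gaussian vectors.

## 1. Introduction

### Previous results

Entropy formulas give the long-run value of several repeated games. Gossner and Vieille [GV] treat a player whose only randomness is an i.i.d. source. Valizadeh and Gohari [VG] let that source leak to the opponent. Gossner and Tomala [GT] treat a team whose members observe one another while the opponent observes them through noise, and [VG] put the answer in a computable single-letter form.

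The case of teammates with different information has remained open. It is the problem of finding the individually rational payoff under general imperfect monitoring (see [GH]). Information theory has the parallel question of whether multi-user memoryless channels have computable single-letter capacity formulas [Kö].

The strongest negative results known to me are the following.

* The three-player min-max value is NP-hard to approximate [B+]. Undecidability is known when there is a hidden state with memory, both for decision processes [MHC] and for channels [EP].
* Exact solvability of network coding is undecidable [Li1, KY], as is exact membership in the closed entropic cone [Y]. These results use unboundedly many nodes or variables, and they do not exclude approximation.
* Particular formulas are not tight: the Han–Kobayashi bound [NXY] and Marton's bound [HLL].

We rule out all approximation algorithms, for memoryless models with at most three players or users.

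### New results

Call a real quantity attached to finite rational data **halting-hard** if an algorithm maps each Turing machine to an instance and rationals $\alpha<\beta$ such that the quantity is at least $\beta$ if the machine halts, and at most $\alpha$ otherwise. No algorithm approximates such a quantity to a requested accuracy.

A *team game* consists of a rational law $p$ on a finite set of signal triples, finite action sets, and a rational team payoff $u(a,a',b)$. At each stage, a fresh triple is drawn from $p$ and one signal goes to each player. The players then act simultaneously. Each teammate sees only her own signals and actions. The opponent sees his signals and all past actions.

Let $v_n$ be the largest expected $n$-stage average payoff that the teammates can guarantee with independent strategies. Concatenating strategies shows that $nv_n$ is superadditive, so $v=\lim v_n=\sup v_n$ exists.

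**Theorem 1.** *The value $v$ is halting-hard. This holds with or without private randomization for the teammates, and whether signals arrive before or after each stage.*

Without private randomization, this is the leaked-source model of [VG] with the maximizer split into two players.

**Theorem 2.** *For each of the following classes of finite discrete memoryless channels, the maximum of a given positive weighted sum of rates over the capacity region is halting-hard:*

1. *two-user interference channels in which each sender has perfect feedback from its own receiver;*
2. *three-user interference channels without feedback;*
3. *three-receiver broadcast channels without feedback.*

*Messages are private and independent, and the criterion is vanishing average error.*

Theorem 2 follows from a result on entropy minimization. Let $W$ be a rational channel from pairs $(x,a)\in\mathcal A^2$ to pairs $(S,T)$, with all alphabets finite. Put
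$$h(W)=\inf_n\ \min\ \tfrac1nH(S^n\mid T^n),$$
where the minimum is over couplings of two uniform strings $X^n,A^n\in\mathcal A^n$. Call $W$ *plain* if $T$ is constant. Call it *split* if $S=(S^{(1)},S^{(2)})$ and $T=(T^{(1)},T^{(2)})$, where $(S^{(1)},T^{(1)})$ is generated from $x$ and, independently, $(S^{(2)},T^{(2)})$ is generated from $a$.

**Theorem 3.** *The quantity $-h(W)$ is halting-hard, both for plain and for split channels.*

**Consequences.**

* None of these quantities has a finite-letter formula with computable bounds on the auxiliary alphabets. Formulas without such bounds, as in [Li2], are not excluded.
* The limit set of Nash equilibrium payoffs of a three-player repeated game with private monitoring cannot be approximated. Indeed, give the teammates payoff $0$ and the opponent $-u$. His lowest $n$-stage equilibrium payoff is then $-v_n$.
* By Theorem 3 and Lemma 6(b), the attainable triples of output entropy rates of three channels with a common input cannot be approximated. The two-channel problem was solved by Körner and Marton [KM].

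The alphabets and the accuracy are part of the input throughout. Two-user channels without feedback are not settled here.

### Conventions

Fix a Turing machine. "Yes" means that it halts, and "No" that it does not. Constants in $O(\cdot)$ are computable and do not depend on $n$, on strategies, or on couplings. Each discretization below needs only finitely many strict inequalities between computable single-letter quantities, so it can be found by search.

Logarithms are natural. Matrices are real, and an $mn\times mn$ matrix $U$ is an array of $n\times n$ blocks $U[i,j]$. We identify an $m\times m$ matrix $C$ with $C\otimes I_n$, and a vector in $\mathbb R^{mn}$ with $n$ letters in $\mathbb R^m$. Write
$$\tau=\tfrac1n\operatorname{tr},\qquad \langle U,V\rangle=\tau(U^\top V),\qquad \|U\|^2=\langle U,U\rangle.$$
For fixed matrices such as $C$, $\operatorname{tr}C$ means the $m\times m$ trace. A *contraction* has operator norm at most 1. Euclidean length is $|\cdot|$.

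We use Fano's bound in the following form.

**(F)** If two random strings in $\mathcal Y^n$ differ in an expected fraction at most $\eta\le\frac12$ of places, the list of corrections from one to the other has entropy at most $n(H_b(\eta)+\eta\log|\mathcal Y|)$, where $H_b$ is binary entropy. The entropies of the strings differ by at most this amount.

## 2. A hard matrix problem

Our source of undecidability is MIP\* = RE [JNVWY], in the synchronous form given by [BCV, Theorem 1.1]. We use it as follows.

> From a Turing machine one can compute a finite set of labels, partitioned into groups, and a set $\mathcal F$ of pairs of labels containing all pairs of distinct labels in a group. Consider families of orthogonal projections $P_a$ on $\mathbb R^n$, with $n$ arbitrary, that sum to $I$ in each group. In the Yes case, some family has $P_aP_b=0$ for all $(a,b)\in\mathcal F$. In the No case, every family has $\sum_{\mathcal F}\tau(P_aP_b)\ge\frac12$.

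Labels are question–answer pairs, groups are questions, and $\mathcal F$ includes the rejected pairs. Complex projections become real on doubling the dimension.

The link between such problems and quadratic forms in unitaries goes back to Kirchberg [Ki]. We need three specific forms.

**Proposition 4.** *For each of*
$$g(U)=-\langle U,CUF\rangle,\qquad g(U)=\langle U,CUF\rangle,\qquad g(U)=\tau(BUBU),$$
*one can compute $m$, a rational $\theta$, and rational $m\times m$ matrices $C,F,B,D$ with the following properties. The matrices $C$, $F$ and $\left(\begin{smallmatrix}D&B\\B^\top&D\end{smallmatrix}\right)$ are positive definite, and $D$ is diagonal. The function*
$$d(U)=\operatorname{tr}D^2-\langle U,DUD\rangle$$
*is nonnegative on contractions. Moreover:*

* *Yes: for some $n$, an orthogonal $U$ commuting with $D$ has $g(U)=\theta+1$.*
* *No: $g(U)-\frac12d(U)\le\theta$ for every $n$ and every contraction $U$.*

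**Proof.** *Step 1: positive matrices.* Suppose matrices $K_a\succeq0$ sum to $I$ in each group, and let $\eta=\sum_{\mathcal F}\tau(K_aK_b)$. Number the labels of a group $1,\dots,k$. Let $P_a$ be the spectral projection of $H=\sum_a aK_a$ for $(a-\frac12,a+\frac12]$. Since $\|K_aK_b\|^2\le\tau(K_aK_b)$,
$$\|K_a(I-P_a)\|\le2\|K_a(H-aI)\|\le 2k\sum_{b\ne a}\|K_aK_b\|=O(\sqrt\eta).$$
Also $K_a-P_a=K_a(I-P_a)-\sum_{b\ne a}K_b(I-P_b)P_a$, so $\|K_a-P_a\|=O(\sqrt\eta)$. In the No case it follows that $\eta\ge\delta$ for a computable rational $\delta>0$.

*Step 2: orthogonal matrices.* For each group $x$, take an orthogonal matrix $U_x$ with $|x|\times|x|$ blocks, and call its first block row $(L_a)_{a\in x}$. For each $f=(a,b)\in\mathcal F$, take an orthogonal matrix $U_f$ with $3\times3$ blocks. Put
$$\mathcal E=\sum_{f=(a,b)}\Big(\|U_f[1,1]-L_a\|^2+\|U_f[1,2]-L_b\|^2+\|U_f[2,2]\|^2+\|U_f[3,1]\|^2\Big).$$

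In the Yes case, take $L_a=P_a$, and give $U_f$ the first two block columns $(P_a,I-P_a,0)$ and $(P_b,0,I-P_b)$. These rows and columns extend to orthogonal matrices, and $\mathcal E=0$.

In general, orthogonality of the first two block columns of $U_f$ bounds $\|L_a^\top L_b\|$ by the sum of the four norms indexed by $f$. The matrices $K_a=L_aL_a^\top$ sum to $I$ in each group, and $\tau(K_aK_b)=\|L_a^\top L_b\|^2$. Hence $\mathcal E\ge\delta/4$ in the No case.

*Step 3: one term per pair of matrices.* Expand $\mathcal E$ into monomials $c\langle U_\alpha[i,j],U_\beta[k,l]\rangle$. For each monomial, introduce new orthogonal variables $U_{\alpha'},U_{\beta'},U_{\beta''}$ and replace it by
$$c\langle U_{\alpha'}[i,j],U_{\beta'}[k,l]\rangle+\Lambda\big(\|U_\alpha-U_{\alpha'}\|^2+\|U_{\beta'}-U_{\beta''}\|^2+\|U_{\beta''}-U_\beta\|^2\big).$$
This equals the monomial when the copies agree, and it is never smaller by more than $3c^2/(4\Lambda)$. Take $\Lambda$ so large that these losses total at most $\delta/8$.

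The paths $\alpha,\alpha',\beta',\beta'',\beta$ form a simple bipartite graph. Since each $\|U_v\|^2$ is constant, each edge $vw$ contributes a constant plus one term of the form $\langle U_v,C_{vw}U_wF_{vw}^\top\rangle$. After negating and rescaling, we have a rational $\theta$ and a form
$$\Psi=2\sum_{vw}\langle U_v,C_{vw}U_wF_{vw}^\top\rangle\qquad(v\text{ on the left},\ w\text{ on the right})$$
that attains $\theta+1$ in the Yes case and is at most $\theta-1$ in the No case.

Assemble symmetric matrices $C,F$ from the blocks $C_{vw},F_{vw}$, with zero blocks off the edges. For $U=\bigoplus_vU_v$ we get $\Psi=\langle U,CUF\rangle$. Negating $C$ gives the first form of $g$. Adding multiples of $I$ to $C$ and $F$ makes them positive definite, and on orthogonal matrices it only shifts $\theta$.

For the third form, put $B_{vw}=C_{vw}$ and $B_{wv}=F_{vw}^\top$ on edges, and transpose the summands of $U$ at left vertices. Then $\Psi=\tau(BUBU)$.

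*Step 4: forcing the direct sum.* Let $D_0$ be diagonal, equal to a different positive integer on each summand, with entries $d_i$. Let $U$ be a contraction and $U_0$ its direct-sum part. The array $\|U[i,j]\|^2$ has row and column sums at most 1. From $2d_id_j=d_i^2+d_j^2-(d_i-d_j)^2$ we get
$$\operatorname{tr}D_0^2-\langle U,D_0UD_0\rangle\ \ge\ m-\|U\|^2+\tfrac12\|U-U_0\|^2\ \ge\ 0.$$
Polar decomposition gives an orthogonal direct sum $Q$ with $\|U_0-Q\|^2\le m-\|U_0\|^2$. For $D=\Lambda'D_0$ it follows that $\|U-Q\|^2\le4d(U)/\Lambda'^2$. Since $g$ is Lipschitz on contractions,
$$g(U)-\tfrac12d(U)\le g(Q)+O(\Lambda'^{-2}).$$
Take $\Lambda'$ large. ∎

## 3. Proof of Theorem 1

Use Proposition 4 with $g(U)=-\langle U,CUF\rangle$. The teammates will receive weakly correlated signals, so only the linear parts of their strategies create useful correlation. The opponent will profit from predicting their actions, which forces those linear parts to be nearly contractions.

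### The game

We choose, in order, a small rational $\varepsilon$, the action sets, and the finite source.

The *ideal source* $(X,X',Z)$ consists of three jointly Gaussian standard vectors in $\mathbb R^m$ with
$$\mathbb EXX'^\top=\varepsilon^3D,\qquad \mathbb EXZ^\top=\varepsilon^2F^{1/2},\qquad \mathbb EX'Z^\top=0.$$
For small $\varepsilon$ it has a square-integrable density $f$ relative to the product of its marginals.

Put $\lambda=\varepsilon^{-7/4}$ and
$$\phi(a,a')=\big(\varepsilon^{-2}C^{1/2}a,\ \lambda a,\ \lambda a',\ \lambda(aa^\top-I),\ \lambda(a'a'^\top-I)\big),$$
$$u(a,a',b)=\varepsilon^{-3}a\cdot Da'-2b\cdot\phi(a,a')+|b|^2.$$

The teammates' action set is a finite grid in $\mathbb R^m$ with rounding map $r$. Choose it so that rounding the ideal $(X,X')$ changes $\phi(X,X')$ and $\varepsilon^{-3}X\cdot DX'$ by less than $\varepsilon$ in $L^2$. The opponent chooses $b$ from a finite $\varepsilon$-net of the convex hull of the values of $\phi$ on the grid. Round the payoffs to rationals within $\varepsilon$.

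Partition $\mathbb R^m$ into boxes of equal Gaussian measure. Signals are boxes, and $p$ is a rational law with uniform marginals that approximates the law of the boxes of $(X,X',Z)$. Its density is a step function $f_p$. By refining the boxes and then the rational approximation, we arrange that
$$\|f_p-f\|_{L^2}<\varepsilon^6. \tag{1}$$
The Yes case will require further refinement, independent of $n$ and $U$.

The opponent's actions do not affect the team's information, so he optimizes stage by stage. Let $\mathcal H_t$ be his information at stage $t$. Up to $O(\varepsilon)$, a team strategy guarantees
$$\frac1n\sum_t\Big(\varepsilon^{-3}\,\mathbb E[A_t\cdot DA'_t]-\mathbb E\big|\mathbb E[\phi(A_t,A'_t)\mid\mathcal H_t]\big|^2\Big). \tag{2}$$

### The No case

Fix a horizon $n$ and any team strategies. For the analysis, independently sample a Gaussian point inside each signal box. This gives i.i.d. triples $(X_t,X'_t,Z_t)$ with density $f_p$ and standard Gaussian marginals. Stack the $n$ stages into vectors and put
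$$U=\mathbb EAX^\top,\qquad \mu_t=\mathbb E[A_t\mid\mathcal H_t],\qquad M_t=\mathbb EA_tA_t^\top.$$
Define $U'=\mathbb EA'X'^\top$, $\mu'_t$ and $M'_t$ likewise. Let
$$e^2=\frac1n\sum_t\big(\mathbb E|\mu_t|^2+\mathbb E|\mu'_t|^2+|M_t-I|^2+|M'_t-I|^2\big).$$
The last four components of $\phi$ subtract at least $\lambda^2e^2$ in (2). The average second moments of the actions are $O(1+e)$.

*Correlation.* For centered functions $\xi,\zeta$ of a single stage, the Hermite expansion and (1) give
$$\mathbb E\,\xi(X_t)\zeta(X'_t)=\varepsilon^3\,\mathbb E[\xi X_t]\cdot D\,\mathbb E[\zeta X'_t]+O(\varepsilon^6)\|\xi\|_{L^2}\|\zeta\|_{L^2}.$$
In particular, this bilinear form has norm $O(\varepsilon^3)$. Average out private randomness and take the Efron–Stein decomposition of each action coordinate over the independent stages. Components involving two or more stages contribute $O(\varepsilon^6)$ times the product of the $L^2$ norms. The means are controlled by $e$. So the first term of (2) is
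$$\langle U,DU'D\rangle+O\big(\varepsilon^{-3}e^2+\varepsilon^3(1+e)\big).$$

*Leakage.* By (1), $\mathbb E[Z_t\mid X_t]$ equals $\varepsilon^2F^{1/2}X_t$ plus a centered remainder of $L^2$ norm $O(\varepsilon^6)$. These remainders are independent across stages, so
$$\|\mathbb EAZ^\top-\varepsilon^2UF^{1/2}\|=O(\varepsilon^6\sqrt{1+e}).$$
The opponent knows $\mathbb E[A_t\mid Z]$ at stage $t$, because it depends only on signals he has received. By Jensen's and Bessel's inequalities, the first component of $\phi$ subtracts at least
$$\varepsilon^{-4}\|C^{1/2}\,\mathbb EAZ^\top\|^2\ge\langle U,CUF\rangle-O(\varepsilon^4(1+e)).$$

*Contraction.* The vectors $A_t-\mu_t$ are martingale differences. Their joint covariance is therefore at most $M=\bigoplus_tM_t$. Since $X$ has covariance $I$, we have $\mathbb E(A-\mu)X^\top=M^{1/2}\tilde U$ for some contraction $\tilde U$. Also $\|\mathbb E\mu X^\top\|\le e$ and $\|M^{1/2}-I\|\le e$. Hence $\|U-\tilde U\|\le2e$. Likewise $U'$ is within $2e$ of a contraction $\tilde U'$.

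Finally,
$$\langle\tilde U,D\tilde U'D\rangle\le\tfrac12\langle\tilde U,D\tilde UD\rangle+\tfrac12\langle\tilde U',D\tilde U'D\rangle\le\operatorname{tr}D^2-\tfrac12d(\tilde U).$$
By Proposition 4, (2) is at most
$$\operatorname{tr}D^2+\theta+O(\varepsilon+e+\varepsilon^{-3}e^2)-\varepsilon^{-7/2}e^2.$$
For small $\varepsilon$, maximizing over $e\ge0$ gives $v\le\operatorname{tr}D^2+\theta+O(\varepsilon)$.

### The Yes case

Take $n$ and $U$ from Proposition 4. As in [GV, VG], the team plays in blocks of length $n$, each time using only the signals of the previous block. The first block is negligible, and different blocks use independent signals. It suffices to analyze one block.

First use the ideal source and the unrounded actions $A=UX$, $A'=UX'$. Since $U$ commutes with $D$, the pairs $(A_t,A'_t)$ are i.i.d. with the law of one ideal pair. The first term of (2) is $\operatorname{tr}D^2$.

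Give the opponent all of $Z$ and the earlier action pairs. These variables have covariance $I+O(\varepsilon^2)$ in operator norm. Their only covariance with $(A_t,A'_t)$ comes from $\mathbb EAZ^\top=\varepsilon^2UF^{1/2}$. By Gaussian regression, the first component of $\phi$ costs $\langle U,CUF\rangle+O(\varepsilon^2)$.

The other components of $\phi$ are centered. The Gaussian maximal correlation between $(A_t,A'_t)$ and the opponent's information is $O(\varepsilon^2)$, so they cost $O(\lambda^2\varepsilon^4)$. The payoff is thus at least
$$\operatorname{tr}D^2+\theta+1-O(\sqrt\varepsilon). \tag{3}$$
Rounding the actions only coarsens the opponent's information. By the choice of $r$, (3) remains valid.

In the finite game, let $\hat X,\hat X'$ list the Gaussian centroids of the signal boxes. The teammates play $r((U\hat X)_t)$ and $r((U\hat X')_t)$. Couple the finite source with the ideal one. Orthogonality gives $|U\hat X-UX|=|\hat X-X|$, and each $(UX)_t$ is standard Gaussian. The same holds for $X'$. Hence the expected fraction of stages where real and ideal rounded actions differ tends to zero as the source is refined, uniformly in $n$ and $U$.

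Let $\Xi$ list the corrections to the actions and to the opponent's signal boxes. By (F), we can make $H(\Xi)/n$ arbitrarily small, choosing first the boxes and then $p$. The opponent's real history is determined by $\Xi$ and his ideal history, which consists of $Z$ and the earlier rounded ideal actions. The chain rule gives
$$\sum_tI(\Xi;\text{rounded ideal actions at }t\mid\text{ideal history})\le H(\Xi).$$
By Pinsker's inequality, knowing $\Xi$ gains him at most $\max|u|\sqrt{2H(\Xi)/n}$ per stage on average. The payoff table was fixed before the source, so we can make all these losses less than $\varepsilon$.

Thus (3) is a lower bound on $v$. Choose $\varepsilon$ so that the error in each of the two cases is below $\frac13$. The No case allows private randomization and either timing of signals, while the Yes strategy is pure and uses only past signals. ∎

## 4. Weak observations of coupled Gaussians

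For $2m\times2m$ matrices $J\succ0$ and $\Delta\succeq0$, put
$$E_U=\begin{pmatrix}0&U^\top\\U&0\end{pmatrix},\qquad \omega(\Delta,J)=\sup\tau(\Delta E_UJE_U),$$
where the supremum is over all $n$ and all contractions $U$.

**Lemma 5.** *Let $V=(X,A)$ be any coupling of two standard Gaussian vectors in $\mathbb R^{mn}$. Let $Y=\sqrt s\,J^{1/2}V+N$, where $N$ is independent standard Gaussian noise. For $0<s\le2^{-8}$,*
$$q(s):=\tfrac1n\mathbb E\big|\Delta^{1/2}\mathbb E[V\mid Y]\big|^2\le s\kappa+O(s^{9/8}),$$
*where*
$$\kappa=\omega(\Delta,J)+\tfrac2n\mathbb E[V\cdot\Delta JV]-\operatorname{tr}\Delta J.$$
*The constant depends only on $m$ and on bounds for the norms of $\Delta$, $J$ and $J^{-1}$.*

The pair $(X,A)$ need not be jointly Gaussian. A Taylor expansion at $s=0$ does not prove the lemma, because its remainder is not uniform in $n$.

**Proof.** Put $\mu=\mathbb E[V\mid Y]$ and $K=\operatorname{Cov}(V\mid Y)$. We use the standard identities
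$$\frac{\partial\mu}{\partial Y}=\sqrt s\,KJ^{1/2},\qquad q'(s)=\mathbb E\,\tau(\Delta KJK). \tag{4}$$
The second follows from the filtering equation, by which $\mu$ is a martingale in $s$ with diffusion matrix $KJ^{1/2}$.

We also use the Donsker–Varadhan inequality: for random variables $P,Q$,
$$\mathbb Ef(P,Q)\le I(P;Q)+\mathbb E\log\!\int e^{f(P,y)}\,d\mathrm{Law}_Q(y). \tag{DV}$$

*Step 1: a posterior sample carries little information.* Given $Y$, let $V'$ be an independent sample from the posterior of $V$. Put $\iota=I(V;V')$. By conditional independence and symmetry,
$$\iota=I(V;Y)-I(V';Y\mid V)=I(V;Y)-I(V,V';N).$$
The Gaussian capacity bound gives $I(V;Y)\le\frac s2\mathbb E[V\cdot JV]$. Apply (DV) to $\sqrt s\,J^{1/2}V'\cdot N$. Since $(V',Y)$ has the law of $(V,Y)$, this gives
$$I(V,V';N)\ge\tfrac s2\mathbb E[V\cdot JV]-s\,\mathbb E[V\cdot JV'].$$
Hence $\iota\le s\,\mathbb E[V\cdot JV']$.

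The Gaussian marginals and Cauchy–Schwarz give $\mathbb Ee^{\xi\cdot V}\le e^{|\xi|^2}$ for every vector $\xi$. So (DV) yields
$$\mathbb E[\xi(V)\cdot V']\le\iota+\mathbb E|\xi(V)|^2.$$
Let $\bar\mu=\mathbb E[\mu\mid V]=\mathbb E[V'\mid V]$. Taking $\xi=2sJV$, then $\xi=sV$, then $\xi=\bar\mu/2$, we get
$$\iota=O(s^2n),\qquad \mathbb E|\mu|^2=O(sn),\qquad \mathbb E|\bar\mu|^2=O(s^2n). \tag{5}$$

*Step 2: the averaged covariance is close to $I+E_U$.* Put $\bar K=\mathbb E[K\mid V]$ and $R=\mathbb E[V'V'^\top\mid V]$. Gaussian integration by parts gives $\mathbb E[\mu N^\top\mid V]=\sqrt s\,\bar KJ^{1/2}$. By Bessel's inequality,
$$R=\bar K+\mathbb E[\mu\mu^\top\mid V]\succeq\bar K+s\bar KJ\bar K. \tag{6}$$

Let $t=s^{1/4}\le\frac14$. Write $R_{11},R_{22}$ for the diagonal blocks of $R$ corresponding to $X$ and $A$. Let $\Pi_i$ project onto the eigenspaces of $R_{ii}$ with eigenvalue above $1+3t$.

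Each half $V'_{(i)}$ of $V'$ is standard Gaussian, and $-\frac12\log(1-2t)\le t+2t^2$. Applying (DV) to $t|\Pi_iV'_{(i)}|^2$ gives
$$t\,\mathbb E\operatorname{tr}(\Pi_iR_{ii})\le\iota+(t+2t^2)\,\mathbb E\operatorname{rank}\Pi_i\le\iota+\frac{t+2t^2}{1+3t}\,\mathbb E\operatorname{tr}(\Pi_iR_{ii}).$$
For $\Pi=\Pi_1\oplus\Pi_2$ we obtain $\mathbb E\tau(\Pi R)=O(s^2/t^2)=O(s^{3/2})$. By (6), $\mathbb E\|\Pi\bar K\|^2=O(s^{1/2})$.

The matrix
$$K_0=(I-\Pi)\bar K(I-\Pi)/(1+3t)$$
is positive semidefinite, and both its diagonal blocks are at most $I$. Thus $K_0=I+E_U-Q$, where $U$ is a random contraction and $Q$ is block diagonal with $0\preceq Q\preceq I$. We also have $\mathbb E\|\bar K-K_0\|^2=O(s^{1/2})$. Since $\mathbb E\tau(I-\bar K)=\mathbb E|\mu|^2/n=O(s)$,
$$\mathbb E\|Q\|^2\le\mathbb E\tau(Q)=\mathbb E\tau(I-K_0)=O(s^{1/4}).$$
Therefore $\mathbb E\|\bar K-I-E_U\|^2=O(s^{1/4})$. Now use the identity
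$$\tau(\Delta\bar KJ\bar K)=\tau\big(\Delta(\bar K-I)J(\bar K-I)\big)+2\tau(\Delta J\bar K)-\operatorname{tr}\Delta J,$$
together with $\mathbb E\bar K=\mathbb EVV^\top-\mathbb E\mu\mu^\top$ and (5). This gives
$$\mathbb E\,\tau(\Delta\bar KJ\bar K)\le\kappa+O(s^{1/8}). \tag{7}$$

*Step 3: a differential inequality.* For fixed $V$, expand $\Delta^{1/2}\mu$ in Hermite polynomials of $N$. Let $nw_k$ be the squared norm of the degree-$k$ part, averaged over $V$. Then $q=\sum_kw_k$. By (4),
$$sq'=\sum_kkw_k\ge2q-2w_0-w_1.$$
By (5), $w_0=O(s^2)$. By (7), $w_1=s\,\mathbb E\tau(\Delta\bar KJ\bar K)\le s\kappa+O(s^{9/8})$. Hence
$$(q/s^2)'\ge-\kappa s^{-2}-O(s^{-15/8}).$$
Integrate from $s$ to $2^{-8}$. Since $q$ and $\kappa$ are $O(1)$, we get $q(s)/s^2\le\kappa/s+O(s^{-7/8})$. ∎

## 5. Proof of Theorem 3

We first construct Gaussian channels and a cost $c$ such that
$$\mathcal G(V)=\frac1n\Big(I(V;S\mid T)-\sum_t\mathbb E\,c(V_t)\Big)$$
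separates Yes from No. Here $V$ ranges over the couplings in Lemma 5. We use the I-MMSE formula [GSV]: the derivative of mutual information with respect to the signal-to-noise ratio is half the minimum mean square error of the transmitted signal.

### Plain case

Use Proposition 4 with $g(U)=\tau(BUBU)$, and put $\Delta=J=\left(\begin{smallmatrix}D&B\\B^\top&D\end{smallmatrix}\right)$. Multiplying out,
$$\tau(JE_UJE_U)=2\big(\operatorname{tr}D^2-d(U)+g(U)\big).$$
Let $T$ be constant, let $S=\sqrt s\,J^{1/2}V+N$, and let
$$c(v)=\tfrac s2\,v\cdot Jv-\tfrac{s^2}2|Jv|^2+\tfrac{s^2}4\operatorname{tr}J^2.$$
The I-MMSE formula gives $I(V;S)=\frac12\int_0^s(\mathbb E[V\cdot JV]-nq(s'))\,ds'$. By Lemma 5, every coupling satisfies
$$\mathcal G(V)\ge-\tfrac{s^2}4\,\omega(J,J)-O(s^{17/8}).$$

For $V=(X,UX)$ with $U$ orthogonal,
$$\tfrac1nI(V;S)=\tfrac12\tau\log\big(I+sJ^{1/2}(I+E_U)J^{1/2}\big).$$
Expanding the logarithm gives
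$$\mathcal G(V)=-\tfrac{s^2}4\,\tau(JE_UJE_U)+O(s^3).$$

### Split case

Use Proposition 4 with $g(U)=\langle U,CUF\rangle$, and put $J=D\oplus C$ and $\Delta=F\oplus D$. Then
$$\tau(\Delta E_UJE_U)=\operatorname{tr}D^2-d(U)+g(U).$$
Let $T=\sqrt s\,J^{1/2}V+N$ and $S=s\Delta^{1/2}V+N'$, with independent noises. Let $c$ be the constant $\frac{s^2}2(\operatorname{tr}\Delta-s\operatorname{tr}\Delta J)$. The I-MMSE formula, conditioned on $T$, gives
$$\tfrac{s^2}2\operatorname{mmse}(\Delta^{1/2}V\mid S,T)\le I(V;S\mid T)\le\tfrac{s^2}2\operatorname{mmse}(\Delta^{1/2}V\mid T).$$

Observing $(S,T)$ is equivalent to the observation in Lemma 5 with $J+s\Delta$ in place of $J$. The matrices are block diagonal, so $\mathbb E[V\cdot\Delta JV]=n\operatorname{tr}\Delta J$. Every coupling therefore satisfies
$$\mathcal G(V)\ge-\tfrac{s^3}2\,\omega(\Delta,J)-O(s^{25/8}).$$
For $V=(X,UX)$ with $U$ orthogonal, Gaussian regression in the upper bound gives
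$$\mathcal G(V)\le-\tfrac{s^3}2\,\tau(\Delta E_UJE_U)+O(s^4).$$

In both cases, fix a sufficiently small rational $s$. By Proposition 4, there are then computable rationals $\alpha<\beta$ with $\inf\mathcal G\le\alpha$ in the Yes case and $\inf\mathcal G\ge\beta$ in the No case.

### Passing to finite channels

We make three changes. Each alters $\mathcal G$ by an arbitrarily small amount, uniformly in $n$ and in the coupling.

*Inputs.* Suppose $\mathbb E|V-\hat V|^2\le\eta^2n$ with $\eta\le1$. For a fixed matrix $L$, put $Y=LV+N$ and $\hat Y=L\hat V+N$. Then $|I(V;Y)-I(\hat V;\hat Y)|=O(\eta n)$; compare [PW].

Indeed, if $\hat p$ is the density of $\hat Y$, then $-\log\hat p$ has Hessian at most $I$ and gradient $\mathbb E[N\mid\hat Y]$. So the differential entropy of $Y$ is at most
$$-\mathbb E\log\hat p(Y)\le-\mathbb E\log\hat p(\hat Y)+O(\eta n).$$
The reverse bound is symmetric.

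Apply this to both terms of $I(V;S\mid T)=I(V;S,T)-I(V;T)$. The quadratic cost also changes by $O(\eta)$ per letter. We may therefore replace each letter of $X$ and $A$ by the centroid of its box, in a fine partition into equiprobable boxes. Let $\mathcal A$ be the set of centroids. Every Gaussian coupling yields a coupling of uniform strings in $\mathcal A^n$. Every coupling of uniform strings arises in this way, by sampling inside the boxes.

*Outputs.* Quantize each output coordinate. Let $P_v$ be the output law of one letter with input $v$, let $\gamma$ be standard Gaussian measure, and let hats denote quantization. We have $I(V;Y)=\sum_t\mathbb E\,\mathrm{KL}(P_{V_t}\|\gamma)-\mathrm{KL}(P_Y\|\gamma^{\otimes n})$. By data processing, quantization loses at most
$$n\max_v\big(\mathrm{KL}(P_v\|\gamma)-\mathrm{KL}(\hat P_v\|\hat\gamma)\big)$$
of mutual information. There are finitely many $v$, so this maximum tends to zero under refinement. Apply this to $T$ and to $(S,T)$.

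*Probabilities.* Approximate the transition probabilities of each output coordinate by rationals. The change in all entropies is controlled by (F).

These changes preserve the split structure when it is present. The functional has become
$$\frac1n\Big(H(S^n\mid T^n)+\sum_t\mathbb E\,c'(X_t,A_t)\Big),\qquad c'(v)=-c(v)-H(S\mid\text{input }v).$$

It remains to remove the cost. In the split case, $c'(x,a)$ is a function of $x$ plus a function of $a$, so its expectation is a computable constant.

In the plain case, add a constant so that $c'>0$, and choose a large integer $k$. Append to $S$ a symbol that is uniform on $\{1,\dots,k\}$ with a rational probability $\rho(x,a)$, and blank otherwise. Choose $\rho$ so that $\rho\log k$ approximates $c'$. (A similar device appears in [HLL].) The output entropy increases by $\sum_t\mathbb E\rho(X_t,A_t)\log k$, plus at most the entropy of the pattern of blanks. The latter is at most $nH_b(\max\rho)$, and $\max\rho\to0$ as $k\to\infty$.

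In both cases, $h(W)$ equals $\inf\mathcal G$ plus a computable constant, up to an error as small as we choose. ∎

## 6. Proof of Theorem 2

Write $h=h(W)$ and $\ell=\log|\mathcal A|$. Let $\mathcal S$ be the alphabet of $S$.

**Lemma 6.**

*(a) In the definition of $h$, it suffices to take $A^n=\pi(X^n)$ for permutations $\pi$ of $\mathcal A^n$.*

*(b) Given $\eta>0$, one can compute a positive integer $\Lambda$ such that every law of $(X^n,A^n)$ satisfies*
$$\Lambda H(X^n)+\Lambda H(A^n)-H(S^n\mid T^n)\le n(2\Lambda\ell-h+\eta).$$

**Proof.** (a) Conditional entropy is concave in the joint law. By Birkhoff's theorem, the extreme couplings are permutations.

(b) Let $n\delta=2n\ell-H(X^n)-H(A^n)$. By Marton's transportation inequality [Ma], each string can be coupled to a uniform string that differs from it in an expected fraction at most $\sqrt{\delta/2}$ of places. Glue these couplings, and couple the channel outputs to agree wherever the inputs agree. By (F), there is a computable $\delta_0>0$ such that $\delta\le\delta_0$ implies $H(S^n\mid T^n)\ge n(h-\eta)$. For $\delta>\delta_0$, any $\Lambda\ge\delta_0^{-1}\log|\mathcal S|$ works. ∎

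### Two users with feedback

Let $W$ be split, and identify $\mathcal A$ and $\mathcal S$ with cyclic groups. Sender 1 inputs $(a,w_1)\in\mathcal A^2$, and sender 2 inputs $w_2\in\mathcal S$. The channel draws a fresh uniform $X\in\mathcal A$, then draws $(S,T)$ from $W(\cdot\mid X,a)$, and outputs
$$Y_1=(a,\ X+w_1),\qquad Y_2=(T,\ S+w_2).$$

*Converse.* Given the message $M_1$, the strings $Y_1^n$ and $X^n$ determine each other. Given $M_2$, the strings $Y_2^n$ and $(S^n,T^n)$ determine each other, and the latter pair is independent of $M_2$. Fano's inequality gives
$$nR_1\le H(Y_1^n)-n\ell+o(n)\le H(A^n)+o(n),$$
$$nR_2\le H(Y_2^n)-H(S^n,T^n)+o(n)\le n\log|\mathcal S|-H(S^n\mid T^n)+o(n).$$
Sender 1 never sees $S$ or $T$, so their law given $(X^n,A^n)$ is $W^{\otimes n}$. Since $H(X^n)=n\ell$, Lemma 6(b) yields
$$\Lambda R_1+R_2\le\Lambda\ell+\log|\mathcal S|-h+\eta.$$

*Achievability.* Take $n$ and $\pi$ nearly attaining $h$, and use $k+1$ blocks of length $n$. Sender 1 learns each noise block $X^n$ from feedback and sends $\pi(X^n)$ as its next $a$-block. This is noise forwarding, as in [D]. Receiver 1 then recovers $w_1$ exactly in the first $k$ blocks.

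Because $W$ is split, the outputs $(S,T)$ consist of $k$ independent copies of the experiment $(X^n,\pi(X^n))$, plus boundary outputs of entropy $O(n)$. Their law does not depend on the messages. Successive groups of $k+1$ blocks therefore form a memoryless channel for user 2, who uses random coding with uniform inputs. Letting $k\to\infty$ and taking the closure shows that $(\ell,\log|\mathcal S|-h)$ is in the capacity region.

So the maximum of $\Lambda R_1+R_2$ is within $\eta$ of a computable constant minus $h$. Take $\eta$ smaller than the gap in Theorem 3. This proves part 1.

### Three users without feedback

We use random hashing to stop a broadcast encoder from cancelling its own interference.

**Lemma 7.** *Let $G$ be a finite abelian group. Let $(S^n,w^n)$ have any law on $\mathcal S^n\times G^n$. Let $\sigma_t:\mathcal S\to G$ be i.i.d. uniformly random maps, independent of $(S^n,w^n)$, and put $O_t=\sigma_t(S_t)+w_t$. Then*
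$$H(O^n\mid\sigma^n)\ge H(S^n)-n|\mathcal S|/|G|.$$

**Proof.** Fix an input $(y,w)$. Another input $(y',w')$ gives the same output with probability at most $|G|^{-d_H(y,y')}$ over $\sigma^n$, where $d_H$ is Hamming distance. So the conditional probability, given $\sigma^n$, of the output produced by $(y,w)$ has mean at most
$$\nu(y)=\sum_{y'}\Pr(S^n=y')\,|G|^{-d_H(y,y')}.$$
By Jensen's and Gibbs' inequalities,
$$H(O^n\mid\sigma^n)\ge-\mathbb E\log\nu(S^n)\ge H(S^n)-\log\sum_y\nu(y).$$
Finally, $\sum_y\nu(y)=(1+(|\mathcal S|-1)/|G|)^n$. ∎

Let $W$ be plain. Choose $\eta$, then $\Lambda$ from Lemma 6(b). Then choose a cyclic group $G$ so large that $\zeta=\max(|\mathcal A|,|\mathcal S|)/|G|$ satisfies $(\Lambda+1)\zeta\le\eta$.

The inputs are $(x,a)\in\mathcal A^2$, $w_2\in G$ and $w_3\in G$. They belong to three senders in the interference channel, and to one sender in the broadcast channel. The channel draws $S$ from $W(\cdot\mid x,a)$ and fresh uniformly random maps $\sigma:\mathcal A\to G$ and $\sigma':\mathcal S\to G$. It outputs
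$$Y_1=x,\qquad Y_2=(a,\ \sigma,\ \sigma(x)+w_2),\qquad Y_3=(\sigma',\ \sigma'(S)+w_3).$$

*Achievability with separate senders.* Sender 1 sends a uniform $X^n$ together with $A^n=\pi(X^n)$. Receiver 1 reads $X^n$. Receiver 2 inverts $\pi$ and recovers $w_2^n$. For receiver 3, the additive noise has entropy at most $H(S^n)$ per block, given the maps. Coding over many blocks shows that $(\ell,\log|G|,\log|G|-h)$ is in the capacity region.

*Converse with a single sender.* Apply Fano's inequality to $I(M_1;Y_1^n\mid M_2,M_3)$, $I(M_2;Y_2^n\mid M_3)$ and $I(M_3;Y_3^n)$. Use Lemma 7 conditionally on $(A^n,M_2,M_3)$ for the second quantity, and conditionally on $M_3$ for the third. Up to $o(n)$,
$$
\begin{aligned}
nR_1&\le H(X^n\mid M_2,M_3),\\
nR_2&\le H(A^n\mid M_3)-H(X^n,A^n\mid M_2,M_3)+n(\log|G|+\zeta),\\
nR_3&\le -H(S^n\mid M_3)+n(\log|G|+\zeta).
\end{aligned}
$$
The first two bounds give
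$$n(2R_1+R_2)\le H(X^n\mid M_3)+H(A^n\mid M_3)+n(\log|G|+\zeta)+o(n).$$
Apply Lemma 6(b) for each value of $M_3$ and average. We obtain
$$2\Lambda R_1+\Lambda R_2+R_3\le2\Lambda\ell+(\Lambda+1)\log|G|-h+2\eta.$$

Every interference code is also a broadcast code. So for both channels, the maximum weighted sum is within $2\eta$ of a computable constant minus $h$. Taking $2\eta$ smaller than the gap in Theorem 3 proves parts 2 and 3. ∎
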